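# Sharp Strichartz estimates for elastic waves in bounded domains

Claude

*Autonomous unpublished manuscript*

**Abstract.** We determine the local $L^q_tL^r_x$ estimates, $2<q,r<\infty$, for a smooth, heterogeneous, isotropic elastic body in $\mathbb R^3$ with traction-free boundary and nonzero Poisson ratio at the boundary. The answer does not depend on the shape of the body. For a clamped body we prove that an estimate holds exactly when it holds for two scalar Dirichlet wave equations. As an application, global well-posedness and finite-dimensional attractors for the semilinear Lamé system extend from cubic to all subquintic nonlinearities.

## 1. Introduction

Let $\Omega\subset\mathbb R^3$ be a bounded domain with smooth boundary $\Gamma$ and outer normal $\nu$. Let $\rho,\lambda,\mu\in C^\infty(\overline\Omega)$, with $\rho$, $\mu$ and $\lambda+2\mu$ positive. Elastic waves solve
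$$\rho u_{tt}=\operatorname{div}\sigma(u),\qquad \sigma(u)=\lambda(\operatorname{div}u)I+\mu(\nabla u+\nabla u^{\top}).$$
The pressure and shear speeds are given by $c_P^2=(\lambda+2\mu)/\rho$ and $c_S^2=\mu/\rho$.

Put $\mathcal L=-\rho^{-1}\operatorname{div}\sigma+C_0$. Let $L_{\rm cl}$ and $L_{\rm fr}$ be its self-adjoint realizations in $L^2(\rho\,dx)$ with the clamped condition $u|_\Gamma=0$ and the free condition $\sigma(u)\nu|_\Gamma=0$. For the free problem we assume
$$3\lambda+2\mu>0\ \text{ on }\overline\Omega,\qquad \lambda\ne0\ \text{ at every point of }\Gamma. \tag{F}$$
This includes all media with $\lambda,\mu>0$. The constant $C_0$ is chosen so that the operators are $\ge1$. By Duhamel's formula its value does not affect the estimates below.

Throughout,
$$2<q,r<\infty,\qquad \beta=\tfrac12-\tfrac1r,\qquad s_c=3\beta-\tfrac1q .$$
We say that a self-adjoint operator $A\ge 1$ satisfies $\mathrm S(q,r,s)$ if
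$$\|e^{it\sqrt A}f\|_{L^q([0,1];L^r)}\le C\|A^{s/2}f\|_{L^2}.$$
Sobolev embedding gives this with $s=3\beta$. The scale-invariant value is $s=s_c$.

### Previous results

For the constant-coefficient Lamé system in the whole space, Strichartz estimates are proved in [1, 12].

For the scalar wave equation on general domains, scale-invariant estimates are due to Burq, Lebeau and Planchon [5]. Blair, Smith and Sogge [2] extended them to the range $3/q+2/r\le1$. For strictly convex boundaries with the Dirichlet condition, Ivanovici, Lascar, Lebeau and Planchon [9] reached $1/q<5\beta/6$. The problem of finding the sharp scalar range was raised in [2] and, to our knowledge, is still open. Burq and Schippa [6] treat Maxwell's equations with a perfectly conducting boundary.

The arguments of [2, 6] reflect the solution across the boundary. Reflection does not preserve the clamped or free Lamé problem, in which the boundary converts pressure waves into shear waves and back. We know of no earlier estimate up to the boundary, for either problem on a general domain, that improves on Sobolev embedding. The lack of Strichartz estimates is recorded as an obstacle in [16, §1]. Accordingly, the attractor theory for the linearly damped Lamé system [3, 4] stops at cubic growth.

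### New results

**Theorem 1 (free boundary).** *Assume* (F). *Then $L_{\rm fr}$ satisfies $\mathrm S(q,r,s)$ if and only if*
$$s\ \ge\ \max\Big\{3\Big(\frac12-\frac1r\Big)-\frac1q,\ \ \frac52\Big(\frac12-\frac1r\Big)\Big\}.$$
*In particular, the scale-invariant estimate holds if and only if $2/q+1/r\le1/2$.*

Thus finite-energy waves lie in $L^5_tL^{10}_x$, and this pair is exactly on the edge of the range. The scalar $L^4_tL^{12}_x$ estimate fails for every such body.

**Theorem 2 (clamped boundary).** *$L_{\rm cl}$ satisfies $\mathrm S(q,r,s)$ if and only if the scalar Dirichlet operators $1-\Delta_{\mathrm g}$ satisfy it for both metrics $\mathrm g=c_P^{-2}dx^2$ and $\mathrm g=c_S^{-2}dx^2$.*

By [2], the clamped estimate therefore holds with $s=s_c$ whenever $3/q+2/r\le1$. By [9], it holds for $1/q<5\beta/6$ if $\Gamma$ is strictly convex for both metrics. The two speeds need not be distinct.

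Next consider, with either boundary condition,
$$\rho u_{tt}-\operatorname{div}\sigma(u)+\alpha u_t+\nabla G(u)=b. \tag{1.1}$$
Here $\alpha\ge0$, $b\in L^2(\Omega)$, $G\in C^2(\mathbb R^3)$, and $|\nabla^2G(z)|\le C(1+|z|)^{p-1}$ with $p\ge1$. Let $\mathcal V=H^1_0$ in the clamped case. In the free case let $\mathcal V=H^1$ and assume (F). Put $\mathfrak a(u,u)=\int\sigma(u):\nabla u$.

**Theorem 3.**

1. *If $p\le5$, data in $\mathcal V\times L^2$ give a unique local solution with $(u,u_t)\in C_t(\mathcal V\times L^2)$ and $u\in L^5_tL^{10}_x$.*
2. *If $p<5$ and $G(z)\ge-C(1+|z|^2)$, the solution is global.*
3. *Let $p<5$ and $\alpha>0$. Suppose that for some $M\in\mathbb R$ the form $\mathfrak a(u,u)-2M\|u\|_2^2$ is coercive on $\mathcal V$, and*
$$G(z)\ge-M|z|^2-C,\qquad z\cdot\nabla G(z)\ge-2M|z|^2-C.$$
*Then* (1.1) *has a compact global attractor of finite fractal dimension in $\mathcal V\times L^2$.*

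We do not treat large-data global existence at $p=5$. The condition $\lambda|_\Gamma\neq0$ is used once, in the sufficiency part of Theorem 1, and we do not know whether it can be removed.

### Method

We use a form of $\mathcal L$ that resembles the modified Lamé operator of Bocanegra-Rodríguez, Nunes Monteiro and Seminario-Huertas [4]. The expression
$$\mathcal N=\sum_{i,j}\partial_iu_j\partial_ju_i-(\operatorname{div}u)^2$$
is a divergence. Hence $\mu\mathcal N$ contributes only lower-order terms to the operator, even when $\mu$ varies. Now
$$\begin{aligned}\sigma(u):\nabla u&=(\lambda+\mu)(\operatorname{div}u)^2+\mu|\nabla u|^2+\mu\mathcal N\\&=(\lambda+2\mu)(\operatorname{div}u)^2+\mu|\operatorname{curl}u|^2+2\mu\mathcal N .\end{aligned}$$
In [4] one copy of $\mu\mathcal N$ is removed to gain coercivity. Removing two copies gives the classical form
$$\mathcal L=-c_P^2\nabla\operatorname{div}+c_S^2\operatorname{curl}\operatorname{curl}+\text{(terms of order at most one)}. \tag{1.2}$$

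This splits an elastic wave into scalar waves, which do not satisfy homogeneous boundary conditions. We show that $L^2$ control of their traces is enough. To do so we combine Rellich's hidden regularity [13] with the Christ–Kiselev lemma, in the way local energy estimates are used in [17].

On a free boundary the term $2\mu\mathcal N$ leaves a boundary contribution, and trace control fails for two kinds of waves. Horizontally polarized shear waves solve a Neumann problem. Rayleigh waves solve a wave equation on $\Gamma$, as in Taylor's microlocal description [18]. A Knapp example made of Rayleigh waves gives sharpness.

### Quoted results

We use elliptic regularity [14], Littlewood–Paley theory for $L^r$-valued functions of one variable, and the semiclassical calculus with the Gårding inequalities [19]. We also use the following.

* **(E1)** [2, Theorem 1.1]. On a compact Riemannian 3-manifold with boundary, the Dirichlet and Neumann operators $1-\Delta$ satisfy $\mathrm S(q,r,s_c)$ if $1/q\le2\beta/3$.
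* **(E2)** [11, 15]. On a closed surface, $1-\Delta$ satisfies $\mathrm S(q,r,2\beta-1/q)$ if $1/q\le\beta/2$.
* **(E3)** [7, 17]. Let $K(t,t')$ be a continuous operator-valued kernel defining a bounded map $L^2(I;X)\to L^q(I;Y)$, where $X,Y$ are Banach spaces and $q>2$. Then $K1_{t'<t}$ defines a map whose norm is at most $C_q$ times larger.

## 2. Stationary waves

Let $\mathcal A$ be one of two operators:

* $\mathcal L$, with measure $\rho\,dx$ and boundary operator $Tu=\sigma(u)\nu$;
* $\mathcal A_c=1-\Delta_{c^{-2}dx^2}$ for a smooth $c>0$, with measure $c^{-3}dx$ and $T=c^{-1}\partial_\nu$.

In both cases
$$\langle\mathcal AV,W\rangle-\langle V,\mathcal AW\rangle=\int_\Gamma\big(V\cdot\overline{TW}-TV\cdot\overline W\big).\tag{2.1}$$
If $V|_\Gamma=0$, then $TV=Q\partial_\nu V$ with $Q$ positive definite. For $\mathcal L$ one has $Q=\mu I+(\lambda+\mu)\nu\otimes\nu$.

We write $A$ for the *Dirichlet* realization ($V|_\Gamma=0$) or the *natural* realization ($TV=0$). Its form is coercive, by Gårding's or Korn's inequality. Hence $\|V\|_{H^{2j}}\lesssim\|A^jV\|$ on $\operatorname{Dom}A^j$. Norms without a subscript are $L^2$ norms, and $\|\cdot\|_\Gamma$ is the $L^2(\Gamma)$ norm.

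**Order notation.** We consider families $V=V_\tau$ of smooth functions depending continuously on a large frequency $\tau=1/h$. They are measured against a weight $m(\tau)\ge0$. Let $H^j_h$ be the Sobolev norm formed with the derivatives $h\partial$. We write
$$V=O(h^a)\quad\text{if}\quad\|V_\tau\|_{H^j_h(\Omega)}\le C_jh^am(\tau)\ \text{ for all }j.$$
The notation $O_\Gamma(h^a)$ is defined in the same way on $\Gamma$. Families may depend on further parameters, with uniform constants. All constructions are linear, so for fixed $\tau$ we normalize $m=1$. The trace inequality gives
$$V=O(h^a)\ \Longrightarrow\ V|_\Gamma=O_\Gamma(h^{a-1/2}).\tag{2.2}$$

Near $\Gamma$ use coordinates $(x',y)\in\Gamma\times[0,\delta)$ with $y=\operatorname{dist}(x,\Gamma)$. Put $D=h\partial_y$ and $n=\nabla y$, and extend $n$ smoothly to $\overline\Omega$. Let $\theta\in C_c^\infty([0,\delta))$ equal $1$ near $0$.

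**Definition.** An *$\mathcal A$-wave* is a family with $V=O(1)$ and $(h^2\mathcal A-1)V=O(h)$. For $\mathcal A_c$ we say *$c$-wave*; the equation is then equivalent to $(h^2c^2\Delta+1)V=O(h)$. A family is *tame* if all its derivatives $(h\partial)^\gamma V$, including $V$, have trace $O_\Gamma(1)$.

Commutators gain a factor $h$. So waves are preserved by $h\partial_j$ and by multiplication by smooth scalar functions. Every $O(h)$ family is a tame wave.

A wave is tame as soon as $V$ and $DV$ have traces $O_\Gamma(1)$. Indeed, up to $O(h)$, the equation expresses $D^2V$ through tangential derivatives of $V$ and $DV$.

**Lemma 4.** *Any two $\mathcal A$-waves satisfy*
$$\Big|\int_\Gamma\big(V\cdot\overline{hTW}-hTV\cdot\overline W\big)\Big|\le C.\tag{2.3}$$
*A wave that vanishes on $\Gamma$ is tame.*

*Proof.* Multiply (2.1) by $h$ and use the two wave equations to get (2.3).

If $V|_\Gamma=0$, take $W=\theta DV$. Since $hTV=-QDV$, we get $\|DV\|_\Gamma\le C$. Apply this to the waves $(hX_1)\cdots(hX_j)V$, where the $X_i$ are smooth vector fields tangent to $\Gamma$. By (2.2), the commutators with $D$ have trace $O_\Gamma(h^{1/2})$. Hence $DV|_\Gamma=O_\Gamma(1)$. ∎

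**Lemma 5.** *Let $U$ be an $\mathcal L$-wave, and put*
$$\phi=-c_P^2\,h\operatorname{div}U,\qquad W=U-h\nabla\phi .$$
*Then $\phi$ is a $c_P$-wave, the components of $W$ are $c_S$-waves, and $h\operatorname{div}W=O(h)$.*

*Proof.* By (1.2) and $\operatorname{curl}U=\operatorname{curl}W$,
$$W=c_S^2h^2\operatorname{curl}\operatorname{curl}W+O(h).$$
It follows that $h\operatorname{div}W=O(h)$, and then that $W=-c_S^2h^2\Delta W+O(h)$. Finally, $h\operatorname{div}W=-c_P^{-2}\phi-h^2\Delta\phi$. ∎

## 3. From stationary waves to Strichartz estimates

For large dyadic $N$ put
$$J=[N/2,3N],\qquad \mathcal SV(t)=\int_Je^{it\tau}V_\tau\,d\tau .$$
Given $(q,r,s)$, call $V$ *good* if, uniformly in $N$,
$$\|\mathcal SV\|_{L^q(\mathbb R;L^r)}\lesssim N^s\|m\|_{L^2(J)}.$$
Goodness is preserved by sums and by multiplication by bounded functions of $x$.

Sobolev's inequality in $x$, with Plancherel's and Bernstein's inequalities in $t$, gives
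$$\|\mathcal SV\|_{L^qL^r}\lesssim N^{s_c+1/2}\Big(\int_J\|V_\tau\|^2_{H^2_h}d\tau\Big)^{1/2}.\tag{3.1}$$
So $O(h^{1/2})$ families are good when $s\ge s_c$.

Fix a Schwartz function $\eta$ with $|\eta|\ge1$ on $[0,1]$ and $\operatorname{supp}\hat\eta\subset[-1,1]$.

**Lemma 6.**

(a) *If every $\mathcal A$-wave satisfying the boundary condition of $A$ is good, then $A$ satisfies $\mathrm S(q,r,s)$.*

(b) *If $A$ satisfies $\mathrm S(q,r,s)$, then $s\ge s_c$.*

*Proof.* Put $f_N=1_{[N,2N)}(\sqrt A)f$ and $u_N=\eta(t)e^{it\sqrt A}f_N$. Bounded $N$ involve only finitely many eigenfunctions. For large $N$ we have $u_N=\mathcal SV$, where
$$V_\tau=(2\pi)^{-1}\hat\eta(\tau-\sqrt A)f_N .$$
By elliptic regularity, $V$ is a wave with weight $m(\tau)=\|V_\tau\|$. Moreover $\|m\|_{L^2}\simeq\|f_N\|$.

(a) The Littlewood–Paley inequality in $t$ and Minkowski's inequality give
$$\Big\|\sum_N u_N\Big\|_{L^qL^r}^2\lesssim\sum_N\|u_N\|^2_{L^qL^r}\lesssim\sum_N N^{2s}\|f_N\|^2 .$$

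(b) Bernstein's inequality in $t$ gives
$$\|f_N\|_{L^r}\lesssim N^{1/q}\|u_N\|_{L^qL^r}\lesssim N^{s+1/q}\|f_N\|.$$
If $s<s_c$, choose $a\in(0,3\beta)$ with $a>s+1/q$. Summation gives
$$\|f\|_{L^r}\lesssim\|A^{a/2}f\|\le\|f\|^{1-a/2}\|Af\|^{a/2}.$$
This fails for interior bump functions of shrinking width. ∎

The next proposition removes the need for homogeneous boundary conditions.

**Proposition 7.** *Suppose $A$ satisfies $\mathrm S(q,r,s)$. An $\mathcal A$-wave $V$ is good in each of the following cases:*

(i) *$A$ is the Dirichlet realization and $V|_\Gamma=O_\Gamma(1)$;*

(ii) *$A$ is the natural realization and $hTV=O_\Gamma(h^{1/2})$.*

*Proof.* By Lemma 6, $s\ge s_c$. Let $\Pi=1_{[N/4,4N]}(\sqrt A)$. For $\tau\in J$, the spectral theorem and elliptic regularity give
$$\|\Pi Y\|_{H^2_h}\lesssim\|Y\|\quad(Y\in L^2),\qquad \|(1-\Pi)Y\|_{H^2_h}\lesssim\|(h^2A-1)Y\|\quad(Y\in\operatorname{Dom}A).$$

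(i) Put $E=\theta(y/h)\,V|_\Gamma$. Then $E=O(h^{1/2})$ and $V-E\in\operatorname{Dom}A$. Therefore
$$(1-\Pi)V=(1-\Pi)(V-E)+E-\Pi E$$
has $H^2_h$ norm $\lesssim h^{1/2}m$. It is good by (3.1).

It remains to estimate $w=\Pi\mathcal SV$. Let $B=T\Pi:L^2(\Omega)\to L^2(\Gamma)$. By (2.1),
$$w''+Aw=\Pi F-B^*H,\qquad F=\mathcal S\big((\mathcal A-\tau^2)V\big),\quad H=\mathcal S(V|_\Gamma).$$
Apply Lemma 4 to $\hat\eta(\tau-\sqrt A)\Pi f$ and use Plancherel's theorem in $t$. For every interval $I$ of length at most $2$ this gives
$$\|Be^{\pm it\sqrt A}f\|_{L^2(I\times\Gamma)}\lesssim N\|f\|.$$
Compose the dual of this bound with $\mathrm S(q,r,s)$. It follows that
$$H\longmapsto\int_I A^{-1/2}\sin\big((t-t')\sqrt A\big)B^*H(t')\,dt'$$
maps $L^2(I\times\Gamma)$ to $L^q(I;L^r)$ with norm $\lesssim N^{s-1}N=N^s$. By (E3), so does the integral restricted to $t'<t$.

For each $j\in\mathbb Z$, choose $t_j\in[j-1,j]$ at which $\|w\|^2+N^{-2}\|w'\|^2$ is at most its mean over that interval. Duhamel's formula from $t_j$ yields
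$$\|w\|^2_{L^q([j,j+1];L^r)}\lesssim N^{2s}\int_{j-1}^{j+1}\Big(\|w\|^2+\frac{\|w'\|^2+\|F\|^2}{N^2}+\|H\|_\Gamma^2\Big)dt .$$
Sum over $j$, using $\ell^2\subset\ell^q$. By Plancherel's theorem the right side sums to at most $CN^{2s}\|m\|^2_{L^2(J)}$. This proves (i).

If $V_\tau\in\operatorname{Dom}A$, the same argument applies to either realization with $E=H=0$. It gives
$$\|\mathcal SV\|^2_{L^qL^r}\lesssim N^{2s}\int_J\big(\|V_\tau\|^2+h^{-2}\|(h^2A-1)V_\tau\|^2\big)d\tau.\tag{3.2}$$

(ii) Put $E=-(y/h)\,\theta(y/h)\,Q^{-1}hTV$. Then $E=O(h)$ and $T(V-E)=0$. Apply (3.1) to $E$ and (3.2) to $V-E$. ∎

The proof of (3.2) also works on a closed surface, with $s_c$ replaced by $2\beta-1/q$.

## 4. Proof of Theorem 2

Suppose both scalar estimates hold. Let $U$ be an $\mathcal L$-wave vanishing on $\Gamma$. It is tame by Lemma 4. By Lemma 5, the components of $h\nabla\phi$ are tame $c_P$-waves and those of $W$ are tame $c_S$-waves. They are good by Proposition 7(i). So $U$ is good, and Lemma 6(a) applies.

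Conversely, suppose $L_{\rm cl}$ satisfies $\mathrm S(q,r,s)$. Let $v$ be a $c$-wave vanishing on $\Gamma$, with $c=c_P$ or $c=c_S$. It is tame. With $\mathbf e_j$ the standard basis vectors, put
$$U^j=h^2\nabla\partial_jv\quad\text{for }c_P,\qquad U^j=h^2\operatorname{curl}\operatorname{curl}(v\mathbf e_j)\quad\text{for }c_S.$$
These fields are curl-free and divergence-free respectively. By (1.2) they are tame $\mathcal L$-waves, so they are good by Proposition 7(i). In the two cases,
$$v=-c_P^2\sum_jU^j_j+O(h),\qquad v=\tfrac12c_S^2\sum_jU^j_j+O(h).$$
Thus $v$ is good, and Lemma 6(a) finishes the proof. ∎

## 5. The free boundary: sufficiency in Theorem 1

### 5.1 Scalar waves at the boundary

Write $[a]$ for the semiclassical quantization of a symbol $a(x',\xi)$ on $T^*\Gamma$, with $[1]=I$. Symbols belong to the standard classes $S^j$. Put $k=|\xi|^2$.

All traces below are $O_\Gamma(h^{-1/2})$, by (2.2). We write
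$$g\equiv g'\quad\text{if}\quad g-g'=O_\Gamma(h^{1/2}).$$
Then $[a][a']g\equiv[aa']g$. So computations modulo $\equiv$ involve only principal symbols.

For a function $v$ on $\Omega$ put $v_\chi=\theta(y)[\chi]v$. If $v$ is a $c$-wave, so is $v_\chi$. This remains true if $\chi$ depends smoothly on $y$. With $k_y$ the squared length of $\xi$ on the level surface of $y$, a $c$-wave satisfies
$$D^2v=[k_y-c^{-2}]v+O(h)\quad\text{in the collar.}\tag{5.1}$$

**Lemma 8.** *Let $v$ be a $c$-wave and $\kappa=c^{-2}|_\Gamma$.*

(a) *Let $\chi\in C_c^\infty(T^*\Gamma)$ be real, and suppose $\kappa-k\ge\ell$ on its support, where $\ell\in\mathbb R$. Then*
$$\|[\chi]Dv\|_\Gamma^2+\ell\|[\chi]v\|_\Gamma^2\le C.$$

(b) *Let $\chi$ be a symbol with $k-\kappa\ge\varepsilon>0$ on its support. Then*
$$[\chi]Dv\equiv-[\chi\sqrt{k-\kappa}\,]v.$$
*If also $[\chi]v\equiv0$, and $\delta$ is small in terms of $\varepsilon$, then $v_\chi=O(h)$.*

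*Proof.* Put $z=v_\chi$.

(a) Apply (2.3) to $z$ and $cDz$, and use (5.1). This gives
$$\|Dz\|_\Gamma^2+\operatorname{Re}\langle[\kappa-k]z,z\rangle_\Gamma\le C.$$
The symbol $(\kappa-k-\ell)\chi^2$ is nonnegative. By the sharp Gårding inequality,
$$\operatorname{Re}\langle[\kappa-k-\ell]z,z\rangle_\Gamma\ge-Ch\|v\|_\Gamma^2\ge-C.$$

(b) For small $\delta$ there is a real symbol $\tilde e\in S^1$, smooth in $y$, with $\tilde e\gtrsim\langle\xi\rangle$ and $\tilde e^2=k_y-c^{-2}$ on $\operatorname{supp}\chi$. Put $\Lambda=[\tilde e]$ and $z_1=(\Lambda+D)z$. By (5.1),
$$(\Lambda-D)z_1=O(h).$$
For $Y$ vanishing near $y=\delta$, integration by parts in $L^2(\Gamma\times[0,\delta))$ gives
$$\operatorname{Re}\langle(\Lambda\mp D)Y,Y\rangle=\operatorname{Re}\langle\Lambda Y,Y\rangle\pm\tfrac h2\|Y\|_\Gamma^2 .$$
By Gårding's inequality,
$$\|Y\|\lesssim\|(\Lambda-D)Y\|,\qquad \|Y\|\lesssim\|(\Lambda+D)Y\|+h^{1/2}\|Y\|_\Gamma .$$
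Apply the first bound to $z_1$ and its tangential derivatives. The commutator terms are $O(h)$. Normal derivatives are recovered from $Dz_1=\Lambda z_1+O(h)$. Hence $z_1=O(h)$, and its trace gives the first claim.

If $z|_\Gamma\equiv0$, the second bound gives $z=O(h)$ in the same way. ∎

### 5.2 The boundary relations

Let $U$ be an $\mathcal L$-wave with $TU=0$. Take $\phi,W$ from Lemma 5 and define the $c_S$-waves
$$\psi=n\cdot W,\qquad\omega=h\,n\cdot\operatorname{curl}W .$$
On $\Gamma$ put
$$\kappa_P=c_P^{-2},\qquad\kappa_S=c_S^{-2},\qquad d=2k-\kappa_S .$$
By (F), $\kappa_P<\kappa_S$.

We compute with principal symbols. Write $h\nabla=i\xi+nD$, identifying $\xi$ with a vector orthogonal to $n$. Let $W'$ be the tangential part of $W$. Modulo $O(h)$ in the collar,
$$i\xi\cdot W'=-D\psi,\qquad i(n\times\xi)\cdot W'=\omega.$$
Consequently
$$k_yW'=i\xi\,D\psi-i(n\times\xi)\,\omega.\tag{5.2}$$

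The tangential and normal parts of $U$ are $i\xi\phi+W'$ and $D\phi+\psi$. Use (5.1) and $(\lambda+2\mu)\kappa_P=\mu\kappa_S$. The normal part of $h\sigma(U)n$ is then
$$-\lambda\kappa_P\phi+2\mu(D^2\phi+D\psi)=\mu(d\,\phi+2D\psi),$$
and its tangential part is
$$\mu(2i\xi\,D\phi+DW'+i\xi\,\psi).\tag{5.3}$$
Both vanish modulo $\equiv$. Taking the scalar product of (5.3) with $i\xi$ and with $in\times\xi$, we obtain
$$[d]\phi+2D\psi\equiv0,\qquad 2[k]D\phi+[d]\psi\equiv0,\qquad D\omega\equiv0.\tag{5.4}$$

### 5.3 The Rayleigh determinant

Put $e_P=\sqrt{k-\kappa_P}$ and $e_S=\sqrt{k-\kappa_S}$ wherever these are real. For $k>\kappa_S$ define
$$R=d^2-4ke_Pe_S .$$
We recall its classical factorization. With $w=\kappa_S/k$ and $\gamma=\kappa_P/\kappa_S\in(0,1)$,
$$R=\frac{k\kappa_SP(w)}{(2-w)^2+4\sqrt{(1-w)(1-\gamma w)}},$$
where
$$P(w)=w^3-8w^2+(24-16\gamma)w-16(1-\gamma).$$
The polynomial $P$ is strictly concave on $[0,1]$, and $P(0)<0<P(1)=1$. So it has exactly one root $w_R$ in $(0,1)$. This root is simple, hence smooth on $\Gamma$.

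Define the Rayleigh speed by $c_R^{-2}=\kappa_R=\kappa_S/w_R$. Then
$$R=(k-\kappa_R)R_0,\tag{5.5}$$
where $R_0$ and $1/R_0$ are symbols of order zero on every region $k\ge\kappa_S+\varepsilon$.

### 5.4 Decomposition of a free wave

**Proposition 9.** *Every component of $U$ is a finite sum of families of the following types:*

* **(T)** *tame $c_P$-waves or $c_S$-waves;*
* **(N)** *$c_S$-waves $v$ with $Dv\equiv0$;*
* **(R)** *families $v=O(1)$, supported in the collar, with $(h^2c_R^2\Delta_\Gamma+1)v=O(h)$.*

*Proof.* Since commutators gain $h$, each type is preserved by $v\mapsto v_\chi$, also for $y$-dependent $\chi$. Types (T) and (R) are also preserved by semiclassical differential operators.

*Step 1: the region $k\le\kappa_S$.* Say that a trace $g$ is *bounded near* a point of $T^*\Gamma$ if $[\chi]g=O_\Gamma(1)$ for all $\chi$ supported in some neighbourhood of the point. An $L^2$ bound suffices, because $[\chi]g\equiv[\tilde\chi][\chi]g$ for a compactly supported $\tilde\chi$ equal to $1$ on $\operatorname{supp}\chi$. This property is preserved by applying symbols, and by dividing by symbols that do not vanish at the point.

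We claim that $\phi,D\phi,\psi,D\psi$ are bounded near every point with $k\le\kappa_S$.

Suppose first that $k<\kappa_S$ at the point. Lemma 8(a), with $\ell>0$, bounds $\psi$ and $D\psi$. For $\phi$ there are three cases.

* If $k<\kappa_P$, Lemma 8(a) bounds $\phi$ and $D\phi$.
* If $k>\kappa_P$, the second relation in (5.4) bounds $D\phi$. Lemma 8(b) then bounds $\phi$.
* If $k=\kappa_P$, the second relation again bounds $D\phi$. By (F),
$$d=2\kappa_P-\kappa_S=-\frac{\rho\lambda}{\mu(\lambda+2\mu)}\ne0,$$
so the first relation bounds $\phi$.

Now suppose $k=\kappa_S$ at the point. There $d\ne0$ and $k>\kappa_P$. Fix $a\in C_c^\infty$ equal to $-4ke_P/d^2$ near the point. For $\chi$ supported nearby, Lemma 8(b) and (5.4) give
$$[\chi]\psi\equiv[2\chi ke_P/d]\phi\equiv[a][\chi]D\psi .$$
Let $K\geq 1$ bound the $L^2$ operator norm of $[a]$. Shrink the neighbourhood so that $\kappa_S-k\ge-1/(4K^2)$ on it. For real $\chi$ supported there, Lemma 8(a) shows that $X=\|[\chi]D\psi\|_\Gamma$ satisfies
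$$X^2\le C+\frac{(KX+C)^2}{4K^2}\le C'+\tfrac12X^2 .$$
So $D\psi$ is bounded, and hence so is $\psi$. The first relation in (5.4) bounds $\phi$, and Lemma 8(b) bounds $D\phi$. The claim follows.

By compactness there is $\chi_1\in C_c^\infty(T^*\Gamma)$, equal to $1$ near $\{k\le\kappa_S\}$, such that $\phi_{\chi_1}$ and $\psi_{\chi_1}$ are tame.

*Step 2: the region $k>\kappa_S$.* Put $\chi_2=1-\chi_1$. Choose $\delta$ small enough for Lemma 8(b) on its support. For every symbol $a$ supported in $\operatorname{supp}\chi_2$, that lemma turns (5.4) into
$$[ad]\phi\equiv[2ae_S]\psi,\qquad[2ake_P]\phi\equiv[ad]\psi .$$
Elimination gives $[aR]\phi\equiv[aR]\psi\equiv0$. Take $a=\chi_2/R_0$. By (5.5) and the second part of Lemma 8(b),
$$\phi_{(k-\kappa_R)\chi_2}=O(h),\qquad\psi_{(k-\kappa_R)\chi_2}=O(h).$$
Thus $\phi_{\chi_2}$ and $\psi_{\chi_2}$ have type (R).

*Step 3: reconstruction.* Waves vanishing near $\Gamma$ are tame. So $\phi$, $\psi$ and the components of $h\nabla\phi$ are sums of types (T) and (R).

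Choose a real $\chi_0\in C_c^\infty(\{k<\kappa_S\})$ equal to $1$ near $\xi=0$. The wave $W_{\chi_0}$ is tame by Lemma 8(a), and $(1-\theta)W$ is tame as well. With $\chi=1-\chi_0$, identity (5.2) gives
$$W_\chi=n\psi_\chi+\theta\Big[\frac{i\chi\,\xi}{k_y}\Big]D\psi-\theta\Big[\frac{i\chi\,n\times\xi}{k_y}\Big]\omega+O(h).$$
The first two terms are sums of types (T) and (R). The third has type (N), by (5.4). Since $U=h\nabla\phi+W$, the proof is complete. ∎

### 5.5 Proof of sufficiency

Assume first that $1/q\le\beta/2$ and $s=s_c$. Types (T) and (N) are good by (E1) and Proposition 7.

Let $v$ have type (R). Since $\Gamma$ is two-dimensional, $c_R^2\Delta_\Gamma$ is the Laplacian of the metric $\mathrm g_R=c_R^{-2}\mathrm g_\Gamma$. For each $y$, apply (E2) and (3.2) on $(\Gamma,\mathrm g_R)$ to $v(\cdot,y)$ and to $N^{-1}\partial_yv(\cdot,y)$. Integration in $y$ gives
$$\sum_{j=0}^1\big\|(N^{-1}\partial_y)^j\mathcal Sv\big\|_{L^2_yL^q_tL^r_{x'}}\lesssim N^{2\beta-1/q}\|m\|_{L^2(J)} .$$
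Now use the one-dimensional inequality
$$\|f\|_{L^r_y}\lesssim N^\beta\big(\|f\|_{L^2_y}+N^{-1}\|\partial_yf\|_{L^2_y}\big),$$
followed by Minkowski's inequality. This yields
$$\|\mathcal Sv\|_{L^qL^r}\lesssim N^{3\beta-1/q}\|m\|_{L^2(J)}.$$
So type (R) is good. Proposition 9 and Lemma 6(a) give $\mathrm S(q,r,s_c)$.

If $1/q>\beta/2$, apply the case just proved with $q_0=2/\beta>q$. There $s_c=5\beta/2$. Hölder's inequality in time gives $\mathrm S(q,r,5\beta/2)$. ∎

## 6. Necessity in Theorem 1

Suppose $L_{\rm fr}$ satisfies $\mathrm S(q,r,s)$. Lemma 6(b) gives $s\ge s_c$. We must show that $s\ge5\beta/2$. In this section the weight is $m=1$.

**A beam on the boundary.** Take Fermi coordinates along a short geodesic of $\mathrm g_R$, so that
$$\mathrm g_R=(1+O(x_2^2))\,dx_1^2+dx_2^2.$$
Let $\zeta\in C_c^\infty(\mathbb R)$ have small support and equal $1$ near $0$. Put
$$g=h^{-3/4}e^{-ix_1/h}\zeta_h,\qquad\zeta_h=\zeta(x_1)\,\zeta(x_2/\sqrt h).$$
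Then $g=O_\Gamma(h^{-1/2})$. Since $x_2^2\lesssim h$ on its support, direct differentiation gives $[k-\kappa_R]g\equiv0$.

We use the standard quantization in this chart, followed by a fixed cutoff equal to $1$ near the support of $g$. We have $\int h|\xi||\hat\zeta_h(\xi)|\,d\xi\lesssim h^{1/2}$. So for compactly supported $a$, the mean value theorem in $\xi$ gives
$$\big\|[a]g-a(x',-dx_1)\,g\big\|_{L^\infty}\lesssim h^{-1/4}.\tag{6.1}$$

**Extension into the body.** For $z\ge0$ and $k>\kappa_S$ define
$$Z(x',\xi,z)=(i\xi+n\partial_z)\big(2e_S\exp(-e_Pz)\big)+\big(n+ik^{-1}\xi\,\partial_z\big)\big(d\exp(-e_Sz)\big).$$
Freeze the coefficients at $(x',0)$ and replace $h\nabla$ by $i\xi+n\partial_z$. The first term of $Z$ is then curl-free and the second is divergence-free. They solve the Helmholtz equations with speeds $c_P$ and $c_S$ respectively. So $Z$ solves the frozen principal part of $(h^2\mathcal L-1)Z=0$. By the formulas of §5.2, its frozen traction $h\sigma n$ at $z=0$ equals $i\mu\xi R/k$.

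Choose a real $\chi\in C_c^\infty(\{k>\kappa_S\})$ equal to $1$ near $\{k=\kappa_R\}$, and set
$$U=\theta(y)\,[\chi Z(\cdot,\cdot,y/h)]\,g .$$
All derivatives of $\chi Z$ decay exponentially in $z$. Integration in $y$ therefore gains $h^{1/2}$, and $U=O(1)$.

Unfreezing the coefficients costs a factor $y=hz$, and composing symbols costs a factor $h$. Hence $(h^2\mathcal L-1)U=O(h)$. By (5.5),
$$hTU\equiv-[i\mu\chi\xi R_0/k]\,[k-\kappa_R]g\equiv0 .$$
Proposition 7(ii) now gives
$$\|\mathcal SU\|_{L^qL^r}\lesssim N^{s+1/2}.\tag{6.2}$$

**The lower bound.** The function $n\cdot Z$ is real. At $z=0$ and $k=\kappa_R$ it equals
$$d-2e_Pe_S=d-\frac{d^2}{2k}=\frac{d\,\kappa_S}{2k}>0 .$$
Fix a small $\varepsilon>0$ and consider the region
$$|x_1|\le\varepsilon,\qquad|x_2|\le\varepsilon N^{-1/2},\qquad0\le y\le\varepsilon/N.$$
There, by (6.1) and continuity,
$$n\cdot U_\tau=\tau^{3/4}e^{-i\tau x_1}\big(a_\tau(x)+r_\tau(x)\big)\qquad(\tau\in J),$$
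where $a_\tau\ge a_0>0$ and $|r_\tau|\lesssim N^{-1/2}$.

If also $|t-x_1|\le\varepsilon/N$, taking real parts gives $|\mathcal SU(t,x)|\gtrsim N^{7/4}$. For each $|t|\le\varepsilon/2$ this holds on a set of volume $\simeq N^{-5/2}$. Therefore
$$\|\mathcal SU\|_{L^qL^r}\gtrsim N^{7/4-5/(2r)}.$$
Comparison with (6.2) gives $s\ge\frac54-\frac5{2r}=\frac52\beta$. This completes the proof of Theorem 1. ∎

## 7. Proof of Theorem 3

Once the linear estimates are available, the argument follows the scalar subquintic theory [10].

Let $\mathcal E=\mathcal V\times L^2$. Theorems 1 and 2, with (E1), give $\mathrm S(5,10,1)$. By the energy estimate and Duhamel's formula, a solution of the linear part of (1.1) with source $F$ on $I=[0,t_0]$ satisfies
$$\|(u,u_t)\|_{L^\infty(I;\mathcal E)}+\|u\|_{L^5(I;L^{10})}\le C\big(\|(u,u_t)(0)\|_{\mathcal E}+\|F\|_{L^1(I;L^2)}\big).\tag{7.1}$$
The constant is uniform for bounded $t_0$. With $r_p=10/(6-p)\in[2,10]$, Hölder's inequality gives
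$$\|\nabla G(u)-\nabla G(v)\|_{L^1L^2}\lesssim|I|^{\frac{5-p}5}\,\big\|1+|u|+|v|\big\|^{p-1}_{L^5L^{10}}\,\|u-v\|_{L^5L^{r_p}}.\tag{7.2}$$

**Part 1.** On a short interval the linear solution is small in $L^5L^{10}$. By (7.1) and (7.2), the Duhamel map is a contraction on a small ball of that space. The same estimates on short subintervals give uniqueness.

If $p<5$, the factor $|I|^{(5-p)/5}$ gives a contraction on a ball of any fixed radius. The existence time, the $L^5L^{10}$ bound and the Lipschitz constant of the solution map then depend only on the $\mathcal E$ norm of the data.

**Part 2.** Since $\nabla G(u)\in L^1L^2$, the energy
$$\mathscr E=\tfrac12\int\rho|u_t|^2+\tfrac12\mathfrak a(u,u)+\int\big(G(u)-b\cdot u\big)$$
satisfies $\mathscr E'=-\alpha\|u_t\|_2^2$. Hence $\|(u,u_t)\|^2_{\mathcal E}\le C(1+\|u\|_2^2)$, with $C$ depending on the data. Gronwall's inequality for $\|u\|_2^2$ excludes blow-up.

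**Part 3.** Move the term $-2Mu$ into the linear part. We may then assume that $\mathfrak a$ is coercive, $G\ge-C$ and $z\cdot\nabla G\ge-C$. Estimate (7.1) is unaffected.

As in [4], for small $\varepsilon>0$ the functional $\Upsilon=\mathscr E+\varepsilon\int\rho\,u\cdot u_t$ satisfies
$$\Upsilon'\le-c\|(u,u_t)\|_{\mathcal E}^2+C,$$
$$c\|(u,u_t)\|_{\mathcal E}^2-C\le\Upsilon\le C\big(1+\|(u,u_t)\|_{\mathcal E}^6\big).$$
So a large sublevel set of $\Upsilon$ is bounded, forward invariant and absorbing. The same computation shows that the linear flow decays exponentially. Choose $t_*$ at which its norm is at most $1/4$.

Let $w$ be the difference of two solutions with data in a fixed bounded set. By Parts 1 and 2, the left side of (7.1) for $w$ on $[0,t_*]$ is at most $C\|(w,w_t)(0)\|_{\mathcal E}$. Since $r_p<10$, for every $\varepsilon'>0$ we have
$$\|w\|_{r_p}\le\varepsilon'\|w\|_{10}+C_{\varepsilon'}\|w\|_2.$$
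For small $\varepsilon'$, Duhamel's formula and (7.2) give
$$\|(w,w_t)(t_*)\|_{\mathcal E}\le\tfrac12\|(w,w_t)(0)\|_{\mathcal E}+C\sup_{[0,t_*]}\|w\|_2 .$$

The last term is a compact seminorm on $C([0,t_*];\mathcal V)\cap C^1([0,t_*];L^2)$, and the solution map into that space is Lipschitz on bounded sets. This is quasi-stability in the sense of [8, §3.4]. It is proved there that a dissipative system which is quasi-stable on every bounded forward invariant set has a compact global attractor of finite fractal dimension. ∎
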